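\documentclass[reqno,a4paper,oneside]{amsart}
\usepackage{amssymb,enumitem}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cSet}{\mathbf{cSet}}
\newcommand{\sSet}{\mathbf{sSet}}
\newcommand{\comp}{\mathsf{comp}}
\newcommand{\hcomp}{\mathsf{hcomp}}
\newcommand{\trans}{\mathsf{trans}}
\newcommand{\patch}{\mathsf{patch}}
\newcommand{\Path}{\mathsf{Path}}
\newcommand{\Glue}{\mathsf{Glue}}
\newcommand{\Ext}{\mathsf{Ext}}
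\newcommand{\isNull}{\mathsf{isNull}}
\newcommand{\isContr}{\mathsf{isContr}}
\newcommand{\const}{\mathsf{const}}
\newcommand{\inl}{\mathsf{inl}}
\newcommand{\inr}{\mathsf{inr}}
\newcommand{\push}{\mathsf{push}}

\title{Cubical Type Theory in All Grothendieck $\infty$-Toposes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Grothendieck $\infty$-topos is presented by a model category whose fibrations are the types of a model of the cubical type theory of Cohen, Coquand, Huber, and M\"ortberg.
The model has the De Morgan interval and univalent universes closed under higher inductive types, and it satisfies all judgmental equalities of the theory.
For the $\infty$-topos of spaces, where the question was also open, the model category is the test model structure on De Morgan cubical sets.
\end{abstract}

\maketitle

\tableofcontents

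\section{Introduction}

This paper has two aims.

The first concerns the reach of the model structures of Sattler~\cite{Sat17}, which are built from a cylinder with connections using the glueing construction of~\cite{CCHM}.
On simplicial sets, the construction gives the homotopy theory of spaces.
On the De Morgan cubical sets of~\cite{CCHM} it does not, as Buchholtz and Sattler found (see the introductions of~\cite{CS22,ACCRS}).
We prove that some $\infty$-toposes are missed for every choice of topos and cylinder (Proposition~\ref{no-go}).
On the other hand, every Grothendieck $\infty$-topos is a left exact localization of an instance with a De Morgan interval (Proposition~\ref{realization}).

The second and principal aim is to carry cubical type theory through such a localization without losing any of its equations.
The outcome is Theorem~\ref{main}: \emph{every Grothendieck $\infty$-topos is presented by a model category whose fibrations are the types of a model of the theory of~\cite{CCHM}, with the higher inductive types of~\cite{CHM}.}
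This is the theory on which Cubical Agda is based.
Its theorems, and the results of its computations, therefore hold for ordinary homotopy types and in every Grothendieck $\infty$-topos.
We also deduce that the theory is consistent with excluded middle, choice, and Whitehead's principle taken together (Corollary~\ref{classical}).

Even the case of spaces is recorded as open in~\cite[Section~1.1.2]{CS26} and~\cite{Har26}.
Models in spaces are known when the interval has less structure: no connections~\cite{ACCRS}, one connection~\cite{CS22}, or only a reversal~\cite{CS26}.
Sattler has announced one with both connections (see~\cite{CS26}).
For general $\infty$-toposes, Shulman~\cite{Shu19} interprets type theory with the univalence axiom.
That interpretation does not treat the cubical operations, and it leaves open whether the universes are closed under parametrized higher inductive types.

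Our method is to restrict a cubical model to the types that are null for a suitable family, in the sense of~\cite{RSS}.
Such restrictions have been used to build models of homotopy type theory in~\cite{SU21,CRS21,CHS26}.
What we add is the realization of every $\infty$-topos in this way, and a verification of the cubical computation rules.
The latter requires new composition operations on the universes and on the natural numbers.

The argument is classical.
We work in ZFC with arbitrarily large inaccessible cardinals and make no claim of constructivity.
We do not treat the features of Cubical Agda that go beyond~\cite{CCHM,CHM}, such as indexed inductive families and coinductive types.

\subsection*{Organization of the paper}

Section~\ref{sec:setting} recalls the cubical model and its model structure.
The next three sections deal with an arbitrary left exact localization.
Section~\ref{sec:criterion} identifies its fibrations with null types, Section~\ref{sec:null} interprets the basic type formers and universes, and Section~\ref{sec:hits} interprets higher inductive types and natural numbers.
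Section~\ref{sec:triangulation} produces a localization for each $\infty$-topos.
Section~\ref{sec:model} assembles the main theorem and specializes it to spaces.

\section{Cubical setting}
\label{sec:setting}

\subsection{Category}

Let $\square$ be the De Morgan cube category: a map from the $n$-cube to the $m$-cube is an $m$-tuple in the free De Morgan algebra on $n$ generators.
We write $\cSet$ for presheaves on $\square$ and $\I$ for the representable $1$-cube.

Fix a small category $C$ enriched in $(\cSet,\times)$, and let $\E$ be the category of enriched presheaves on $C$.
We put $h_c = C(-,c)$ and regard cubical sets as constant objects of $\E$.
Then $\E$ is an ordinary presheaf category.
Its representables are the objects $h_c \times \I^n$, and a map $h_c \times \I^n \to X$ is an $n$-cube of $X(c)$.
A reader interested only in spaces may take $C = 1$ and $\E = \cSet$.

We use the internal language of $\E$, with subobject classifier $\Omega$.
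The interval has two properties.
\begin{enumerate}[label=(I.\arabic*)]
\item \label{tiny}
The product of $\I$ with a representable is representable.
In particular, $(-)^\I$ preserves colimits.
\item \label{prime}
The object $\I$ is a De Morgan algebra with $0 \neq 1$ in which $r \vee s = 1$ implies $r = 1$ or $s = 1$.
\end{enumerate}
The second holds because a free De Morgan algebra is free as a bounded distributive lattice.

\subsection{Type theory}

By \emph{cubical type theory} we mean the theory of~\cite[Sections~3--7 and~9.1]{CCHM}, with a cumulative sequence of universes and with the higher inductive types of~\cite[Section~3]{CHM}.
It has dependent products and sums, natural numbers, path and identity types, systems, composition, glue types, spheres, tori, suspensions, propositional truncations, and pushouts.
In a \emph{model}, all operations must commute strictly with substitution and all judgmental equalities must hold, including those that compute composition in each type former.

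In our models, contexts are objects of $\E$.
Extension by an interval variable is the product with $\I$, and restriction by a face formula is passage to a subobject.

A \emph{family} $X$ over $\Gamma$ is a presheaf on the category of elements of $\Gamma$.
We also write $X \to \Gamma$ for its projection.
It is \emph{$\kappa$-small} if its values lie in $V_\kappa$.
For $\varphi : \Omega$, put
\[
O_\varphi = \{\, i : \I \mid \varphi \vee i = 0 \,\}.
\]
A \emph{composition structure} on $X$ assigns to $\gamma : \I \to \Gamma$, $\varphi : \Omega$, and $u : \prod_{i : O_\varphi} X(\gamma\,i)$ an element $\comp(\gamma,\varphi,u)$ of $X(\gamma\,1)$ that equals $u\,1$ when $\varphi$ holds.
Using connections, one derives from it a \emph{filler} extending $u$ to all of $\I$.
A \emph{Kan type} is a family with a composition structure.

\begin{theorem}[\cite{CCHM,OP18,LOPS}] \label{base}
Kan types interpret dependent products and sums, path and identity types, systems, composition, and glue types, with the equations of~\cite{CCHM}.
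For each inaccessible $\kappa$ with $C \in V_\kappa$, these operations preserve $\kappa$-smallness, and there is a closed Kan type $U_\kappa$ such that maps $\Gamma \to U_\kappa$ are in natural bijection with $\kappa$-small Kan types over $\Gamma$.
The universe $U_\kappa$ is univalent.
\end{theorem}

This is the construction of~\cite[Section~8]{CCHM}, axiomatized in~\cite{OP18,LOPS}.
We indicate why it applies to $\E$ with all of $\Omega$ as faces.
By~\ref{prime}, the map $r \mapsto (r = 1)$ is a lattice homomorphism $\I \to \Omega$.
By~\ref{tiny}, universal quantification over $\I$ commutes with disjunction, so it agrees with the syntactic operation $\forall$ on face formulas.
The underlying family of a glue type is defined by cases on whether $\varphi$ holds at a given element, which classically is possible for every $\varphi$.
Finally, \ref{tiny} implies that a composition structure is the same as a compatible choice of composition structures on all restrictions to representables, and this gives $U_\kappa$.

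An \emph{extension operation} on a family sends each $\varphi : \Omega$ and each partial element defined on $\varphi$ to a total element extending it.
It yields a section of $\isContr$.
Conversely, a Kan type with a section of $\isContr$ has an extension operation~\cite[Section~5.1]{CCHM}.

\subsection{Model structure}

Call a map a \emph{cubical fibration} if it lifts against the inclusions
\begin{equation} \label{box}
Z \times \{k\} \cup Z' \times \I \longrightarrow Z \times \I
\end{equation}
for $Z' \subseteq Z$ and $k \in \{0,1\}$.
Up to isomorphism, these maps are the projections of Kan types.
Indeed, fillers solve the lifting problems with $k = 0$, and the reversal gives those with $k = 1$.
Conversely, we get a composition structure from one lifting problem, in which $Z$ is the object of all triples $(\gamma,\varphi,u)$ and $Z'$ is the subobject where $\varphi$ holds.
In the same way, a projection lifts against all monomorphisms exactly if the family has an extension operation.

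\begin{proposition}[after \cite{Sat17}] \label{cubical-structure}
The monomorphisms and the cubical fibrations are the cofibrations and fibrations of a proper combinatorial model structure on $\E$.
\end{proposition}

\begin{proof}
We use the criterion~\cite[Theorem~2.8]{Sat17} for the cylinder $\I \times (-)$.
All its hypotheses but one are supplied by Lemma~3.9, Theorem~4.2, Remark~4.3, and Corollaries~4.6 and~4.9 of that paper, whose proofs do not use the locality assumption made there.
The remaining hypothesis is that fibrations extend along trivial cofibrations.
It holds because every cubical fibration is classified by a map into one of the fibrant objects $U_\kappa$.
The criterion gives right properness, and left properness holds since all objects are cofibrant.
\end{proof}

We call the weak equivalences of this model structure \emph{cubical equivalences} and its trivial cofibrations \emph{anodyne}.

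\section{A criterion for fibrations}
\label{sec:criterion}

\begin{definition} \label{lex}
A \emph{left exact localization} of $\E$ is a cofibrantly generated model structure whose cofibrations are the monomorphisms and whose class $\W$ of weak equivalences satisfies the following:
\begin{enumerate}
\item every cubical equivalence is in $\W$,
\item if a cubical fibration is in $\W$, then so are all its pullbacks.
\end{enumerate}
Its fibrations are called \emph{local fibrations}.
\end{definition}

We fix a left exact localization, with a set $J$ of generating trivial cofibrations, until the end of Section~\ref{sec:hits}.
We first replace $J$ by a single Kan type.

\begin{lemma} \label{generator}
There are a closed Kan type $P$ and a Kan type $B$ over $P$ such that:
\begin{enumerate}
\item the projection $B \to P$ is in $\W$,
\item there is an operation sending $p : P$ and $b, b' : B\,p$ to $p' : P$ with $B\,p' = \Path_{B\,p}(b,b')$,
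\item every map in $J$ factors as an anodyne map followed by a pullback of $B \to P$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\ref{tiny}, a map from $\I$ or $O_\varphi$ to a coproduct lands in the summand containing the image of $0$.
Hence coproducts of closed Kan types are Kan types, and Kan types over the summands assemble to a Kan type over the coproduct.
The class $\W$ is closed under coproducts because all objects are cofibrant.

For $j \colon Y \to Y'$ in $J$, choose an anodyne map $Y' \to P_j$ to a closed Kan type.
Factor $Y \to P_j$ as an anodyne map $Y \to B_j$ followed by a cubical fibration $B_j \to P_j$.
The latter is in $\W$ by 2-out-of-3.
By right properness, $Y' \times_{P_j} B_j \to B_j$ is a cubical equivalence.
Thus the monomorphism $Y \to Y' \times_{P_j} B_j$ is anodyne.
Let $B_0 \to P_0$ be the coproduct of the maps $B_j \to P_j$.
It satisfies~(i) and~(iii).

Now define
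\[
P_{n+1} = \textstyle\sum_{p : P_n} B_n\,p \times B_n\,p,
\qquad
B_{n+1}(p,b,b') = \Path_{B_n\,p}(b,b').
\]
Suppose that $B_n \to P_n$ is in $\W$.
Then so is its pullback $P_{n+1} \to B_n$.
The composite $B_{n+1} \to P_{n+1} \to B_n$ takes an endpoint of a path and is a trivial fibration.
So $B_{n+1} \to P_{n+1}$ is in $\W$.
We take $B \to P$ to be the coproduct over all $n$.
\end{proof}

For a family $X$, an element $p : P$, and $f : B\,p \to X$, put
\begin{align*}
\Ext_X(p,f) &= \textstyle\sum_{x : X} \prod_{b : B\,p} \Path_X(x, f\,b),
\\
\isNull(X) &= \textstyle\prod_{p : P} \prod_{f : B\,p \to X} \isContr(\Ext_X(p,f)).
\end{align*}
These families do not depend on a composition structure on $X$.
If $X$ is a Kan type, then $\isNull(X)$ is a Kan type and a proposition.
It says that each map $\const \colon X \to (B\,p \to X)$ is an equivalence.

\begin{definition}
A \emph{null type} is a Kan type $X$ together with a section of $\isNull(X)$, called its \emph{witness}.
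\end{definition}

Nullity can also be expressed by an algebraic operation.
Let $K\,p$ be the cone on $B\,p$, the pushout of $1 \leftarrow B\,p \times \{0\} \to B\,p \times \I$.
We identify $B\,p$ with its subobject $B\,p \times \{1\}$.
Then $\Ext_X(p,f)$ is the object of extensions of $f$ to $K\,p$.
A \emph{patching operation} on $X$ assigns to $p : P$, $\varphi : \Omega$, and
\[
g : \{\, t : K\,p \mid \varphi \vee t \in B\,p \,\} \to X
\]
an extension $\patch(p,\varphi,g) : K\,p \to X$ of $g$.
This is the same as an extension operation on $\Ext_X(p,f)$, so it yields a section of $\isNull(X)$.

\begin{proposition} \label{criterion}
A map is a local fibration if and only if it is isomorphic to the projection of a null type.
\end{proposition}

\begin{proof}
Let $X \to \Gamma$ be a local fibration.
It is a cubical fibration, so we may take $X$ to be a Kan type.
For any $Z \to P$, write $B_Z$ and $K_Z$ for the pullbacks of $B$ and $K$.
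The apex inclusion $Z \to K_Z$ is anodyne, being a pushout of $B_Z \times \{0\} \to B_Z \times \I$.
The map $B_Z \to Z$ is in $\W$ by Lemma~\ref{generator}(i) and left exactness.
Hence $B_Z \to K_Z$ is in $\W$.
For $Z' \subseteq Z$, it follows by pushout and 2-out-of-3 that the monomorphism
\[
B_Z \cup K_{Z'} \longrightarrow K_Z
\]
is in $\W$.
Take for $Z$ the object of all tuples $(\gamma,p,\varphi,g)$, with $\gamma : \Gamma$ and $g$ as above, and for $Z'$ the subobject where $\varphi$ holds.
A lift in the tautological square is a patching operation on $X$.

Conversely, let $X$ be a null type over $\Gamma$.
Consider a lifting problem from $j \colon Y \to Y'$ in $J$ to its projection, given by $u \colon Y \to X$ and $v \colon Y' \to \Gamma$.
Factor $j$ as an anodyne map $Y \to B_{Y'}$ followed by $q \colon B_{Y'} \to Y'$, as in Lemma~\ref{generator}(iii).
Extend $u$ to $f \colon B_{Y'} \to X$ over $vq$.
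The center of $\Ext_X$ at $f$ consists of a map $x \colon Y' \to X$ over $v$ and a fiberwise homotopy from $xq$ to $f$.
Restricting the homotopy to $Y$, we obtain a map $Y' \times \{0\} \cup Y \times \I \to X$.
It extends to a map $Y' \times \I \to X$ over $v$ by lifting against~\eqref{box}.
The restriction to $Y' \times \{1\}$ solves the problem.
\end{proof}

\begin{remark}
Closing a generating family under path types is the closure under diagonals of Anel, Biedermann, Finster, and Joyal~\cite{ABFJ}.
Shulman uses it for a similar purpose in~\cite{Shu19}.
\end{remark}

\section{Null types}
\label{sec:null}

We now take null types as the types of a model, with sections of the underlying family as terms.
Witnesses are part of the data, so every equation between types has to hold for witnesses too.
All constructions below are internal and hence commute with substitution.

\subsection{Type formers}

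The following closure properties are standard~\cite{RSS}.
We need that their proofs do not mention a universe.

\begin{lemma} \label{closure}
Dependent products, dependent sums, dependent path types, and identity types of null types have witnesses.
So does a Kan type equipped with an equivalence to a null type.
These witnesses are given by fixed terms in the model of Theorem~\ref{base} that do not involve any $U_\kappa$.
\end{lemma}

\begin{proof}
The statement about equivalences follows from naturality of $\const$ and 2-out-of-3.
Up to exchanging arguments, $\const$ for a product is the product of the maps $\const$ for the factors.
For a sum, it is the composite
\[
\textstyle
\sum_{x : X} Y\,x
\longrightarrow
\sum_{x : X} (B\,p \to Y\,x)
\longrightarrow
\sum_{g : B\,p \to X} \prod_{b : B\,p} Y(g\,b)
\]
of a fiberwise equivalence and a base change of an equivalence.
For $\Path_X(x,x')$, it is the action of the equivalence $X \to (B\,p \to X)$ on paths.
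Dependent path types and identity types are equivalent to path types.
\end{proof}

We interpret these type formers by the Kan types of Theorem~\ref{base} with these witnesses.
Their equations, including the rules for composition, are inherited.
Systems of null types are interpreted by glueing Kan types and witnesses along a union of subobjects.

\begin{lemma} \label{glue}
Null types interpret glue types.
\end{lemma}

\begin{proof}
Let $A$ be a null type, and let $T$ be a null type with an equivalence $e \colon T \to A$, both defined on $\varphi$.
Form the Kan type $G = \Glue\,[\varphi \mapsto (T,e)]\,A$.
It equals $T$ on $\varphi$.
The unglueing map $G \to A$ is an equivalence~\cite[Section~7.2]{CCHM}.
By Lemma~\ref{closure}, the proposition $\isNull(G)$ is inhabited, so it is contractible and has an extension operation.
We define the witness of $G$ by extending the witness of $T$.
Then $G = T$ on $\varphi$ as null types.
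The other equations are inherited.
\end{proof}

\subsection{Universes}

Call an inaccessible $\kappa$ \emph{large} if $C$, $P$, and $B$ lie in $V_\kappa$.
For large $\kappa$, put
\[
\mathcal{N}_\kappa = \textstyle\sum_{X : U_\kappa} \isNull(X).
\]
Maps $\Gamma \to \mathcal{N}_\kappa$ are in natural bijection with $\kappa$-small null types over $\Gamma$.

\begin{lemma} \label{universe-null}
The family $\isNull(\mathcal{N}_\kappa)$ has a section.
\end{lemma}

\begin{proof}
We argue in the model of Theorem~\ref{base}, where $\mathcal{N}_\kappa$ is a Kan type as a dependent sum.
Since $\isNull$ is a proposition and $U_\kappa$ is univalent, equivalences between underlying types give paths in $\mathcal{N}_\kappa$.
Fix $p : P$.
We show that the dependent product
\[
\Pi \colon (B\,p \to \mathcal{N}_\kappa) \longrightarrow \mathcal{N}_\kappa
\]
is a homotopy inverse of $\const$.

For $X : \mathcal{N}_\kappa$, we have $\Pi(\const\,X) = (B\,p \to X) \simeq X$.
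For $X : B\,p \to \mathcal{N}_\kappa$ and $b : B\,p$, evaluation at $b$ factors as
\[
\textstyle
\prod_{b'} X\,b'
\longrightarrow
\prod_{b'} \bigl(\Path(b,b') \to X\,b'\bigr)
\longrightarrow
X\,b.
\]
The first map is an equivalence by Lemma~\ref{generator}(ii), since each $X\,b'$ is null.
The second is an equivalence since $\sum_{b'} \Path(b,b')$ is contractible.
Function extensionality now gives a path from $\const(\Pi X)$ to $X$.
\end{proof}

The composition structure of a dependent sum is not the one we need on $\mathcal{N}_\kappa$.
It returns a glue type, but possibly with a witness different from that of Lemma~\ref{glue}.
We therefore replace it.

\begin{proposition} \label{universes}
The objects $\mathcal{N}_\kappa$ for large $\kappa$ interpret cumulative universes in null types, with the rule for composition of~\cite[Section~7.1]{CCHM}.
\end{proposition}

\begin{proof}
For $E : O_\varphi \to \mathcal{N}_\kappa$, define
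\[
\comp(\varphi,E) = \Glue\,[\varphi \mapsto (E\,1, e)]\,(E\,0).
\]
Here $e \colon E\,1 \to E\,0$ is the equivalence associated in~\cite{CCHM} to the reversal of the line $E$, and the glue type is that of Lemma~\ref{glue}.
By that lemma, the result equals $E\,1$ in $\mathcal{N}_\kappa$ when $\varphi$ holds.
So this is a composition structure, and it satisfies the required rule by definition.
Lemma~\ref{universe-null} still provides a witness, because $\isNull$ does not depend on the composition structure.

For $\kappa < \kappa'$, the null type $\mathcal{N}_\kappa$ is $\kappa'$-small and is a subobject of $\mathcal{N}_{\kappa'}$.
The type formers were defined without reference to $\kappa$, so the inclusion preserves them and hence also preserves composition.
\end{proof}

\section{Higher inductive types}
\label{sec:hits}

The higher inductive types of the model of Kan types need not be null.
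We add patching to their constructors, an idea also used in~\cite{SU21,CRS21}.
The arity of patching does not depend on the parameters of the type.
Transport can therefore commute with it strictly, just as it does with homogeneous composition in~\cite{CHM}.

\subsection{Strict algebras}

We define \emph{theories} over a context $\Gamma$, and their algebras, by recursion; compare the cell monads of~\cite{LS20}.
The algebras of the empty theory are the families over $\Gamma$.
A theory $\TT$ may be extended by a \emph{cell}, which consists of:
\begin{itemize}
\item a family $M$ of symbols, with a family of arities $D\,m$ for $m : M$,
\item a map $R : M \to \Omega$,
\item for each $m$ such that $R\,m$ holds, an element $\partial m$ of the free $\TT$-algebra on $D\,m$.
\end{itemize}
An algebra of the extended theory is a $\TT$-algebra $X$ with an element $\alpha(m,f) : X$ for each $m : M$ and $f : D\,m \to X$.
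When $R\,m$ holds, $\alpha(m,f)$ must be the value of $\partial m$ under the homomorphism induced by $f$.
Homomorphisms preserve all operations strictly.
The next lemma is proved together with this definition and provides the free algebras it refers to.

\begin{lemma} \label{initial}
Every theory has free algebras, and in particular an initial algebra.
They can be chosen to commute strictly with substitution, and to be $\kappa$-small for every large $\kappa$ for which the symbols, arities, and generators are $\kappa$-small.
\end{lemma}

\begin{proof}
We use induction on the number of cells.
Generators can be treated as further constants, so we only discuss initial algebras.

Externally, an algebra has a set for each element of $\Gamma$, restriction maps, and a partial operation for each element of each family of symbols.
The arguments of such an operation form a set-indexed tuple, and its domain is cut out by naturality equations.
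By induction, each $\partial m$ is denoted by a term in the earlier operations.
Thus algebras are the models of an infinitary essentially algebraic theory, and the term model is an initial algebra~\cite[Section~3.D]{AR94}.
If $\Gamma$ is representable and the data are $\kappa$-small, this theory lies in $V_\kappa$, and so does its term model.

Let $\sigma \colon \Gamma' \to \Gamma$.
Pullback along $\sigma$ sends $\TT$-algebras to $\sigma^*\TT$-algebras.
Its right adjoint forms internal products over the fibers of $\sigma$, and these are algebras under pointwise operations.
So the adjunction lifts to algebras, and $\sigma^*$ preserves initial algebras.

For strictness, define the value of $H$ at an element $\gamma \colon a \to \Gamma$, with $a$ representable, to be the value at $\mathrm{id}_a$ of the term model of $\gamma^*\TT$.
By the previous paragraph, this set is canonically isomorphic to the value at $\gamma$ of any initial $\TT$-algebra.
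Transferring the structure makes $H$ an initial algebra.
Isomorphisms of initial algebras are unique, so its restriction maps and operations at $\gamma$ depend only on $\gamma^*\TT$.
This is strict stability.
\end{proof}

Two cells are available over every context.
\emph{Homogeneous composition} $\hcomp$ has symbols $\varphi : \Omega$, arity $O_\varphi$, and the generator $1$ as boundary when $\varphi$ holds.
\emph{Patching} has symbols $(p,\varphi,t)$ with $t : K\,p$, arity $\{t' : K\,p \mid \varphi \vee t' \in B\,p\}$, and the generator $t$ as boundary when $\varphi \vee t \in B\,p$ holds.

\begin{definition} \label{signature}
A \emph{signature} $S$ is a theory that consists of $\hcomp$ followed by finitely many \emph{constructors}.
A constructor is a cell with symbols $(a,t) : A \times \I^n$, arity $D\,a$, and a condition $R(a,t) = \psi(t)$, where $A$ and $D$ are Kan types and $\psi$ is a face formula.
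We write $H_S$ for the initial algebra of $S$ extended by patching.
\end{definition}

All the higher inductive types of~\cite{CHM} are given by signatures.
For example, the pushout of $v \colon A_0 \to A_1$ and $w \colon A_0 \to A_2$ has three constructors of empty arity: $\inl$, $\inr$, and $\push(a,r)$ for $a : A_0$ and $r : \I$.
The last has boundary $\inl(v\,a)$ at $r = 0$ and $\inr(w\,a)$ at $r = 1$.
The definition also covers empty types, sums, W-types, and higher truncations.

\subsection{Transport}

Consider a line of signatures $S(i)$ for $i : \I$ that is constant when $\varphi$ holds.
A \emph{transport rule} is an internal operation that, for such a line, turns each $S(1)$-algebra into an $S(0)$-algebra with the same carrier and the same $\hcomp$.
It must leave the algebra unchanged when $\varphi$ holds.

\begin{lemma} \label{rule}
Every signature has a transport rule.
\end{lemma}

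\begin{proof}
Let $X$ be an $S(1)$-algebra.
One constructor at a time, we build an $S(i)$-algebra structure on $(X,\hcomp)$ that is the given one when $i = 1$ or $\varphi$ holds.
Once the earlier constructors are interpreted, the interpretations of the next one at $i$ form the type
\[
\textstyle
\prod_{a : A(i)} \prod_{f : D(i,a) \to X} \prod_{t : \I^n}
\{\, x : X \mid \psi(t) \Rightarrow x = e(i,a,f,t) \,\},
\]
where $e$ is the value of the boundary.
The product over $t$ has a composition structure in the variables $(i,a,f)$: apply $\hcomp$ pointwise, adding $e$ on $\psi(t)$ to the given partial element.
The formula for composition in dependent products then gives the whole type a composition structure in $i$.
We fill from $i = 1$, using the constant line on $\varphi$.
\end{proof}

\begin{example} \label{chm-rules}
The equations for $\trans$ in~\cite[Section~3.3]{CHM} prescribe particular transport rules, and for those types we use them.
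For spheres and tori, the rule is the identity.
For suspensions and truncations, it precomposes the constructors with transport in their nonrecursive arguments.

For pushouts, let $\tau_i$ denote transport from $i$ to $1$ in $A_1$ or $A_2$, and let $a_i : A_0(i)$ be the filler of the transport of $a : A_0(0)$.
The rule is $\inl' = \inl \circ \tau_0$, $\inr' = \inr \circ \tau_0$, and, in the notation of~\cite{CHM},
\[
\push'(a,r) = \hcomp^j
\left[
\begin{array}{l}
r = 0 \mapsto \inl(\tau_{1-j}(v\,a_{1-j})) \\
r = 1 \mapsto \inr(\tau_{1-j}(w\,a_{1-j})) \\
\varphi \mapsto \push(a,r)
\end{array}
\right]
\push(a_1,r).
\]
\end{example}

\begin{proposition} \label{formation}
A transport rule makes $H_S$ a null type, strictly stable under substitution, whose transport commutes with $\hcomp$ and acts on constructors as the rule prescribes.
It is $\kappa$-small if $\kappa$ is large and the Kan types in $S$ are $\kappa$-small.
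\end{proposition}

\begin{proof}
Given a line $S(i)$ that is constant on $\varphi$, apply the rule to $H_{S(1)}$ and keep its patching operation.
The equation for patching does not mention the constructors, so this is an algebra for $S(0)$ extended by patching.
Initiality gives a homomorphism
\[
\trans \colon H_{S(0)} \longrightarrow H_{S(1)}.
\]
By uniqueness, it is the identity on $\varphi$ and is stable under substitution.
The claimed equations say that it is a homomorphism.

Composition is now defined as in~\cite{CHM}.
Given $\gamma : \I \to \Gamma$, let $\trans_i$ be transport along $j \mapsto S(\gamma(i \vee j))$, a line that is constant when $i = 1$.
Put
\[
\comp(\gamma,\varphi,u) = \hcomp(\varphi, \lambda i.\, \trans_i(u\,i)).
\]
When $\varphi$ holds, this is $\trans_1(u\,1) = u\,1$.
Patching provides the witness.
Stability and smallness follow from Lemma~\ref{initial}.
\end{proof}

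\subsection{Elimination}

Let $Y$ be a null type over $H_S$.
The family $\sum_{x : H_S} Y\,x$ has a homogeneous composition: use $\hcomp$ in the first component, and composition in $Y$ along its filler in the second.
The premises of the elimination rule say precisely that this is extended to an $S$-algebra structure for which the first projection is a homomorphism.
We call such an extension a choice of \emph{methods}.

\begin{proposition} \label{elimination}
A choice of methods determines a section of $Y$ that commutes strictly with $\hcomp$ and with all constructors, of every dimension.
It is stable under substitution.
\end{proposition}

\begin{proof}
We lift patching to $\sum_{x : H_S} Y\,x$.
Let an input $(p,\varphi,(g,g'))$ be given, and put $G = \patch(p,\varphi,g) : K\,p \to H_S$.
Let $x$ be the value of $G$ at the apex.
The sections of $Y$ over $G$ that agree with $g'$ on $B\,p$ form the Kan type
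\[
\textstyle\sum_{y : Y\,x} \prod_{b : B\,p} \Path_{i.\,Y(G(b,i))}(y, g'\,b).
\]
It is equivalent to $\Ext_{Y\,x}(p,f)$, where $f\,b$ is the transport of $g'\,b$ back along $G(b,-)$.
Since $Y$ is null, it is contractible and so has an extension operation.
On $\varphi$, the section $g'$ is an element of it.
We extend this partial element and pair the result with $G$.

Initiality now gives a homomorphism $H_S \to \sum_{x : H_S} Y\,x$.
Its composite with the projection is an endomorphism of the initial algebra, hence the identity.
Stability follows from uniqueness.
\end{proof}

\subsection{Natural numbers}

Let $N$ be $H_S$ for the closed signature with a constant $0$ and a unary constructor $s$.
Proposition~\ref{elimination} gives induction with its two computation rules.
However, \cite{CCHM} also requires
\begin{equation} \label{nat-rules}
\comp(\varphi, \lambda i.\,0) = 0,
\qquad
\comp(\varphi, s \circ u) = s(\comp(\varphi,u)),
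\end{equation}
and these are not among the equations imposed on $\hcomp$.
We construct a second composition structure by induction on $N$ itself.

\begin{proposition} \label{nat}
The object $N$ has a composition structure satisfying~\eqref{nat-rules}.
\end{proposition}

\begin{proof}
The projection of a family with an extension operation is a trivial fibration.
By Proposition~\ref{criterion}, such a family is a possible target of induction.

First take the partial map classifier $N_\bot$, with its monomorphism $\eta \colon N \to N_\bot$.
It has an extension operation, so induction gives $d \colon N \to N_\bot$ with $d(s\,x) = \eta\,x$.
Thus $s$ is a monomorphism.

For $u : O_\varphi \to N$, let $F(\varphi,u)$ be the object of extensions of $u$ to $\I$.
It has an extension operation: a partial element defined on $\psi$ combines with $u$ to a map $O_{\varphi \vee \psi} \to N$, which we fill using $\hcomp$.
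Hence the family
\[
Q\,x = \prod_{\varphi : \Omega}\ \prod_{u : O_\varphi \to N,\ u\,0 = x} F(\varphi,u)
\]
has an extension operation too.
We define a section $q$ of $Q$ by induction.
\begin{itemize}
\item
For $q(0)(\varphi,u)$, extend the partial element $\lambda i.\,0$, defined on the proposition that $u$ is constantly $0$.
\item
For $q(s\,x)(\varphi,u)$, consider the proposition that $u = s \circ u'$ for some $u'$.
Since $s$ is a monomorphism, $u'$ is then unique and satisfies $u'\,0 = x$.
Extend the partial element $s \circ q(x)(\varphi,u')$.
\end{itemize}
Put $\comp(\varphi,u) = q(u\,0)(\varphi,u)(1)$.
The computation rules of induction give~\eqref{nat-rules}.
\end{proof}

We interpret the natural numbers by $N$ with this composition structure.
Neither the witness nor the induction principle is affected by the change.

\section{Triangulation}
\label{sec:triangulation}

It remains to find enough left exact localizations.
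We do so by comparing $\E$ with simplicial presheaves.

Let $\Delta^n_\I$ be the subobject of $\I^n$ given by $x_1 \geq \dots \geq x_n$.
It is a retract of $\I^n$ through
\[
(x_1,\dots,x_n) \longmapsto (x_1,\ x_1 \wedge x_2,\ \dots,\ x_1 \wedge \dots \wedge x_n).
\]
These objects form a cosimplicial cubical set.
Cofaces prepend $1$, repeat a coordinate, or append $0$, and codegeneracies omit a coordinate.
Define $T \colon \cSet \to \sSet$ by
\[
(TX)_n = \cSet(\Delta^n_\I, X).
\]
In each degree this is a retract of an evaluation functor, so $T$ preserves limits and colimits.
For cubes without reversals, this functor is studied in~\cite{Sat18,SW21}.

Applying $T$ to hom-objects gives a simplicial category $TC$.
Applying it objectwise gives a functor, also written $T$, from $\E$ to simplicial presheaves on $TC$.
It preserves limits and colimits, so it has both adjoints.

\begin{lemma} \label{quillen}
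For the model structure of Proposition~\ref{cubical-structure}, the functor $T$ is left Quillen to the injective model structure and right Quillen to the projective model structure.
In particular, it preserves all weak equivalences.
\end{lemma}

\begin{proof}
The identity of $\I$ is an edge $\Delta^1 \to T\I$ joining the two endpoints.
The composite $\Delta^1 \times T\I \to T\I \times T\I \to T\I$ with the connection $\wedge$ contracts $T\I$.
So the endpoint inclusions $1 \to T\I$ are trivial cofibrations.
Now $T$ preserves monomorphisms, and it sends~\eqref{box} objectwise to the pushout product of an endpoint inclusion with a monomorphism.
This proves the first claim.
It follows that $T$ preserves weak equivalences, since all objects are cofibrant.

For the second claim, note that $(TX)(c) = \E(h_c \times \Delta^\bullet_\I, X)$.
The two cofaces $h_c \to h_c \times \I$ have empty equalizer, so the latching maps of $h_c \times \Delta^\bullet_\I$ are monomorphisms~\cite[X.4.2]{BK72}.
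Each projection $h_c \times \Delta^n_\I \to h_c$ is a cubical equivalence, being a retract of $h_c \times \I^n \to h_c$.
Thus $h_c \times \Delta^\bullet_\I$ is a cosimplicial resolution.
Mapping out of a cosimplicial resolution preserves fibrations and trivial fibrations~\cite[Section~16.5]{Hir03}.
\end{proof}

We use the standard passage from combinatorial model categories to presentable $\infty$-categories.
Quillen adjunctions induce adjunctions, and left Bousfield localizations at sets of maps correspond to accessible localizations; see~\cite[Section~5.5.4]{Lur09} and~\cite[Chapter~7]{Cis19}.
Write $\E_\infty$ for the $\infty$-category presented by Proposition~\ref{cubical-structure}.
Both model structures on simplicial presheaves present the presheaf $\infty$-category $\mathcal{P}(TC)$ by~\cite[Proposition~4.2.4.4]{Lur09}.

\begin{lemma} \label{essential}
The induced functor $T_\infty \colon \E_\infty \to \mathcal{P}(TC)$ has a fully faithful right adjoint.
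\end{lemma}

\begin{proof}
By Lemma~\ref{quillen}, it has a right adjoint and a left adjoint $L$.
In an adjoint triple, one outer functor is fully faithful if and only if the other is.
So it suffices to show that the unit $\mathrm{Id} \to T_\infty L$ is invertible.
Both sides preserve colimits, and we may check this on representables.

The simplicial presheaf represented by $c$ is $Th_c$, and it is projectively cofibrant.
Maps $Th_c \to TX$ and maps $h_c \to X$ both correspond to vertices of $X(c)$.
Hence the left adjoint of $T$ sends $Th_c$ to $h_c$, with invertible unit.
This is also the derived unit, because $T$ preserves weak equivalences.
\end{proof}

\begin{proposition} \label{realization}
For every Grothendieck $\infty$-topos $\X$, there are $C$ and a left exact localization of $\E$ that presents $\X$.
\end{proposition}

\begin{proof}
By definition~\cite[Definition~6.1.0.4]{Lur09}, there is an accessible left exact localization $\ell \colon \mathcal{P}(C_0) \to \X$, where we may take $C_0$ to be a small simplicial category.

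The topological interval $[0,1]$ is a De Morgan algebra under $\min$, $\max$, and $x \mapsto 1 - x$.
So we can define a category $C$ enriched in $\cSet$, with the objects of $C_0$, by letting the $n$-cubes of $C(c,d)$ be the continuous maps
\[
[0,1]^n \longrightarrow |C_0(c,d)|.
\]
Here we use that geometric realization preserves finite products of compactly generated spaces.
The formulas defining $\Delta^\bullet_\I$ define the topological simplices when read in $[0,1]$.
Hence $TC(c,d)$ is the singular complex of $|C_0(c,d)|$.
Thus $C_0 \to TC$ is a weak equivalence of simplicial categories, and $\mathcal{P}(TC) \simeq \mathcal{P}(C_0)$.

By Lemma~\ref{essential}, the composite $\ell\,T_\infty \colon \E_\infty \to \X$ is an accessible localization.
Take the corresponding left Bousfield localization of $\E$.
It presents $\X$, and its class $\W$ consists of the maps inverted by $\ell\,T_\infty$.

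It remains to check Definition~\ref{lex}(ii).
By Lemma~\ref{quillen}, $T$ sends a pullback square of a cubical fibration to an objectwise pullback square of a Kan fibration.
This is a pullback in $\mathcal{P}(TC)$, and $\ell$ preserves it.
Finally, equivalences in $\X$ are stable under pullback.
\end{proof}

One might hope to avoid localizing by a better choice of topos, cylinder, or cofibrations.
This is impossible already for spaces with a group action.

\begin{proposition} \label{no-go}
Let $\mathcal{F}$ be a Grothendieck topos with a suitable functorial cylinder and a suitable weak factorization system in the sense of~\cite[Section~3]{Sat17}.
Suppose that the cofibrations and the fibrations generated by the cylinder form a model structure.
Then it does not present the $\infty$-topos of spaces over $BG$ for any nontrivial group $G$.
\end{proposition}

\begin{proof}
Suppose that it does.
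In this setting, cofibrations are monomorphisms and all objects are cofibrant.
The contraction of the cylinder gives each generating trivial cofibration a map from its codomain to its domain.
Hence every subterminal object $V$ of $\mathcal{F}$ is fibrant.
As $V \cong V \times V$, it presents a $(-1)$-truncated space over $BG$, which is terminal or initial.
So there is a map $1 \to V$ or a map $V \to 0$.
Thus $1$ has exactly two subobjects.

Call $Y \in \mathcal{F}$ \emph{pointless} if there is no map $1 \to Y$.
A point of a union of subobjects lies in one of them.
So pointless objects are closed under coproducts and under unions of chains of monomorphisms.
They are also closed under pushouts $Y \sqcup_A A'$ along a monomorphism $A \to A'$.
Indeed, pull the pushout back along a point.
The preimage of the subobject $Y$ is $1$ or $0$, and in the second case the preimage of $A'$ is $1$.

Apply the small object argument to a pointless object.
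The codomain of each attached cell maps to its domain and so to the previous stage.
Hence the resulting fibrant replacement is pointless.
An object is therefore pointless exactly if the space over $BG$ that it presents has no section.

Every span can be presented by a span of cofibrations.
So the spaces over $BG$ without a section are closed under coproducts and pushouts, and hence under all small colimits.
But $1 \to BG$ has no section, and its homotopy quotient by $G$ is the terminal object.
\end{proof}

\section{The model}
\label{sec:model}

We can now combine the two halves of the argument.
Recall that cubical type theory means the theory of~\cite{CCHM} with the higher inductive types of~\cite{CHM}, including all judgmental equalities.

\begin{theorem}[Main theorem] \label{main}
Let $\X$ be a Grothendieck $\infty$-topos.
There is a small category enriched in De Morgan cubical sets whose category $\E$ of presheaves carries both a proper Cisinski model structure presenting $\X$ and a model of cubical type theory, related as follows.
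\begin{enumerate}
\item
Contexts are the objects of $\E$, and the interval is the De Morgan interval $\I$.
\item
The projections of types are, up to isomorphism, exactly the fibrations.
\item
Dependent sums and products are composition and pushforward, and path types are path objects.
A map between types is an equivalence exactly if it is a weak equivalence.
\item
For every sufficiently large inaccessible $\kappa$, the $\kappa$-small types are classified by a univalent universe.
These universes are cumulative and closed under all type formers, including the higher inductive types of all signatures in the sense of Definition~\ref{signature}.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the left exact localization of Proposition~\ref{realization}, and let the types be its null types.
The theory is interpreted as follows:
\begin{itemize}
\item products, sums, path types, and identity types by Lemma~\ref{closure},
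\item glue types by Lemma~\ref{glue},
\item universes by Proposition~\ref{universes}, for any increasing sequence of large $\kappa$,
\item higher inductive types by Propositions~\ref{formation} and~\ref{elimination}, with the transport rules of Example~\ref{chm-rules} or, for other signatures, of Lemma~\ref{rule},
\item natural numbers by Proposition~\ref{nat}.
\end{itemize}
Univalence is a theorem of the theory~\cite[Section~7.2]{CCHM}.
This gives~(i) and~(iv), and~(ii) is Proposition~\ref{criterion}.

For~(iii), the descriptions of sums and products hold by construction.
A path type is a local fibration, and the inclusion of constant paths is a cubical equivalence, so it is a path object.
Types over $\Gamma$ are fibrant and cofibrant in the slice.
A map between them is therefore a weak equivalence exactly if it has an inverse up to paths.

Left properness holds since all objects are cofibrant.
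For right properness, let $X \to \Gamma$ be a fibration and $\Gamma' \to \Gamma$ a trivial cofibration.
A lifting problem of $X \times_\Gamma \Gamma' \to X$ against a fibration asks to extend a partial section of a type $Y$ over $X$.
It transposes to a lifting problem of $\Gamma' \to \Gamma$ against the fibration $\prod_X Y \to \Gamma$, so it has a solution.
Thus pullback along fibrations preserves trivial cofibrations, and hence all weak equivalences.
\end{proof}

\begin{remark}
The higher inductive types have their intended meaning in $\X$.
For example, let $H$ be the pushout type of a span of types over $\Gamma$, and let $M$ be the double mapping cylinder of the span in $\E$.
For any type $Y$ over $\Gamma$, the family $M \to Y$ is the type of cocones with vertex $Y$.
The elimination rule shows that restriction from $H \to Y$ to $M \to Y$ is an equivalence.
So $M \to H$ is a weak equivalence, and $H$ presents the pushout in $\X$.
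\end{remark}

We now specialize to spaces.
The category $\square$ is a test category~\cite{BM17}.
Its \emph{test model structure}~\cite{Cis06} has the monomorphisms as cofibrations.
A map $X \to Y$ is a weak equivalence if the functor $\square/X \to \square/Y$ induces a weak equivalence of nerves.

\begin{corollary}[The model in spaces] \label{spaces}
The fibrations of the test model structure on De Morgan cubical sets are the types of a model of cubical type theory, as in Theorem~\ref{main}.
\end{corollary}

\begin{proof}
In Proposition~\ref{realization}, take $C_0 = 1$ and $\ell$ the identity.
Then $\E = \cSet$, and $\W$ consists of the maps that $T$ sends to weak equivalences.
It suffices to show that both natural maps
\[
TX \longleftarrow \operatorname*{hocolim}_{(\I^n \to X) \in \square/X} T(\I^n) \longrightarrow \mathrm{N}(\square/X)
\]
are weak equivalences.
The right one is, since $T(\I^n) = (T\I)^n$ is contractible.
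The left one may be checked in each simplicial degree $k$.
There it is a retract of the map $\operatorname{hocolim} \cSet(\I^k,\I^n) \to X_k$.
The fiber of this map over a cube $x$ is the nerve of the category of factorizations of $x$ through a representable, which has an initial object.
\end{proof}

\begin{corollary} \label{classical}
Cubical type theory is consistent with the conjunction of the following, in all universes:
\begin{enumerate}
\item excluded middle for propositions,
\item choice: $\prod_{x : X} \|Y\,x\|$ implies $\|\prod_{x : X} Y\,x\|$ for a set $X$ and any types $Y\,x$,
\item Whitehead's principle: a merely inhabited type whose iterated loop spaces, including the zeroth, are all connected is contractible.
\end{enumerate}
\end{corollary}

\begin{proof}
We use the model of Corollary~\ref{spaces}.
For a closed type $X$, the simplicial set $TX$ is a Kan complex whose vertices and edges are the global elements of $X$ and the paths between them.
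By Lemma~\ref{quillen}, $T$ preserves path objects and hence loop spaces.
A cubical set without vertices is empty, and the empty cubical set is fibrant and a proposition.
So the empty type has no element, and $\|X\|$ has a vertex only if $X$ does.

Let $Q$ be a family of propositions over $\Gamma$ that has a vertex over each vertex of $\Gamma$.
Then the Kan fibration $TQ \to T\Gamma$ has contractible fibers.
So $Q \to \Gamma$ is a trivial fibration and has a section.
Each of the three statements asks for a section of a family of propositions.
It therefore suffices to prove their closed instances.

For~(i), a closed proposition either has a vertex or is empty.

For~(ii), the components of $TX$ are contractible.
Choosing a vertex in each gives a trivial cofibration $X_0 \to X$ from a discrete cubical set.
By assumption, $Y$ has a section over $X_0$, and this extends to $X$ by lifting.

For~(iii), the hypothesis, taken at each numeral, says that $TX$ is weakly contractible.
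So $X \to 1$ is a trivial fibration, and $X$ is contractible.
\end{proof}

\end{document}
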